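\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\dd}{\mathbf d}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\CLE}{\mathrm{CLE}}

\title{Pivotal measures and the scaling limit of\\ critical random-cluster dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the heat-bath dynamics of the critical planar random-cluster model has a scaling limit for $1\le q<4$. The limit is a reversible Markov process on the conformal loop ensemble $\CLE_\kappa$, in which loops split and merge at double points. It is driven by a conformally covariant measure, which we construct as the limit of the counting measure on pivotal edges. For $2<q<4$ the limit process is not ergodic. Besides standard crossing and arm estimates, the construction uses only the convergence of the static loops to $\CLE_\kappa$. This is due to Kemppainen and Smirnov for $q=2$, and is the subject of a recent preprint for general $q$.

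The main new ingredient is a combinatorial fact: although the update rule is not local, the macroscopically relevant updates form an autonomous finite Markov chain.
\end{abstract}

\tableofcontents

\section{Introduction}

The interfaces of the critical random-cluster (FK) model with cluster weight $q$ are described at large scales by the conformal loop ensemble $\CLE_\kappa$, where $\kappa=4\pi/\arccos(-\sqrt q/2)$. The model also has a natural time evolution, the {\bf heat-bath dynamics}, in which edges are resampled one at a time from their conditional laws. This paper shows that, with suitably slowed clocks, the evolving interfaces converge to a Markov process on $\CLE_\kappa$.

For $q=1$ the edges are independent and the evolution is dynamical percolation. Constructing its scaling limit was a main goal of the project of Garban, Pete and Schramm \cite{GPS2,GPS3}. For $q>1$ there are three new obstacles.

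\medskip\noindent
1) {\bf The update rule is not local.} It depends on whether the endpoints of the edge are connected, and that depends on earlier updates at all scales. Microscopic updates could therefore steer macroscopic ones.

\smallskip\noindent
2) {\bf Pivotality no longer measures influence.} An edge is correlated with a crossing event polynomially more strongly than its chance of being pivotal suggests \cite{DGP,DM}. So it is not clear that pivotal edges still govern the dynamics.

\smallskip\noindent
3) {\bf There is no evident bound on the speed of propagation.} Large loops are rearranged faster than small ones, and each rearrangement changes update probabilities far away.

\medskip
We first recall what is known, and then state the results and outline the proofs.

\subsection{Dynamical percolation and FK dynamics}

For site percolation on the triangular grid, \cite{GPS2} shows that the normalized counting measure on pivotal sites converges to a conformally covariant function of the static limit. Following a proposal of Camia, Fontes and Newman \cite{CFN}, the sequel \cite{GPS3} builds the dynamical limit by switching the points of a Poisson sample from this measure. That limit is ergodic, by the noise sensitivity estimates of \cite{GPS1}. The pivotal measure was later identified as a Minkowski content \cite{HLS}, and the switching of pivotal points was studied in the loop topology in \cite{HS}.

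For $q>1$, the dynamics goes back to Sweeny \cite{Sw}. Deng, Garoni and Sokal \cite{DGS} found numerically that some global observables begin to decorrelate after only a vanishing fraction of the edges has been updated, on a time scale set by the number of pivotal edges. They called this {\bf critical speeding-up}. Our theorem gives a limit on exactly that time scale. Work on such a limit was announced by Garban and Pete (see the references of \cite{DGP}), but we know of no written proof.

\subsection{The main results and techniques}

Fix $1\le q<4$. Let $D$ be the plane or a bounded Jordan domain, in the latter case with free boundary conditions. Let $\Gamma^\delta$ be the collection of oriented interface loops of the critical model in $D$ with mesh $\delta$. Precise definitions are in Section~\ref{s.back}. We use the following static input.

\medskip\noindent
{\bf (C)} \emph{As $\delta\to0$, the collection $\Gamma^\delta$ converges in law to the nested $\CLE_\kappa$ in $D$, denoted by $\Gamma$.}

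\medskip\noindent
We always assume (C) in the plane, and also in $D$ when another domain is considered. For $q=2$, (C) is due to Kemppainen and Smirnov \cite{KS}, and it passes from domains to the plane by mixing. For all $1\le q\le4$, (C) in the plane is part (ii) of the main theorem of the preprint \cite{OAI}. Thus for $q\neq2$ our theorems rest on that preprint. Sections~\ref{s.coupling} and~\ref{s.stab} do not use (C).

Call an edge {\bf $\eps$-important} if four interface arcs run from it to distance $\eps$. Let $\alpha_\delta$ be the probability that an edge is $1$-important in the plane, and put
\[
\tau_\delta=\delta^2/\alpha_\delta .
\]
Given a function $v\ge0$, we run the stationary heat-bath dynamics in which the edge at position $z$ is updated at rate $v(z)\tau_\delta$. Its loop collection at time $t$ is $\Gamma^\delta_t$.

\begin{theorem}[{\bf Scaling limit of the dynamics}]\label{t.main}
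Let $1\le q<4$ and assume {\rm (C)}.
\begin{itemize}
\item[(i)] Let $v\not\equiv0$ be continuous, with compact support in $D$. Then $(\Gamma^\delta_t)_{t\ge0}$ converges in law, in the Skorokhod topology, to a process $(\Gamma_t)_{t\geq0}$. This process is Markov, is reversible with respect to $\CLE_\kappa$, and is not constant in time.
\item[(ii)] If $D=\C$ and $v\equiv1$, the same conclusions hold, with convergence in the sense of finite-dimensional distributions.
\end{itemize}
\end{theorem}

The limit has an explicit description. A {\bf double point} of $\Gamma$ is a point visited twice, by one loop or by two. To {\bf switch} it is to cut both visits and join each incoming end to the outgoing end of the other visit. This merges two loops or splits one. To {\bf update} it with a mark $U\in[0,1]$ is to choose between the present state and the switched one. We take the state in which the two visits lie on different loops if $U\le\sqrt q/(1+\sqrt q)$, and the other state otherwise. Let $\mu^\delta_\eps$ be the measure that gives mass $\tau_\delta$ to each $\eps$-important edge.

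\begin{theorem}[{\bf Pivotal measure and description of the limit}]\label{t.desc}
Assume {\rm (C)}.
\begin{itemize}
\item[(i)] The pair $(\Gamma^\delta,\mu^\delta_\eps)$ converges in law to $(\Gamma,\mu_\eps)$, for the vague topology on measures on $\{z:\mathrm{dist}(z,\partial D)>2\eps\}$. The measure $\mu_\eps$ is a measurable function of $\Gamma$, has no atoms, and is carried by double points.
\item[(ii)] Let $\mu=\mu^\Gamma$ be the increasing limit of $\mu_\eps$ as $\eps\downarrow0$, and let $v$ be as in Theorem~\ref{t.main}{\rm (i)}. Given $\Gamma$, let $\cP$ be a Poisson process of triples $(z,t,U)$ with intensity $v\mu\otimes dt\otimes dU$. For finite $\cQ\subset\cP$, let $\Gamma^\cQ_t$ be obtained from $\Gamma$ by performing the updates of $\cQ$ up to time $t$, in chronological order. Almost surely, as $\cQ$ increases to $\cP$, the path $\Gamma^\cQ$ converges uniformly on bounded time intervals. Its limit is the process of Theorem~\ref{t.main}{\rm (i)}.
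\end{itemize}
\end{theorem}

We will see that $\alpha_\delta=\delta^{\xi+o(1)}$ for some $\xi<2$. The value of this four-arm exponent plays no role in the proofs. It is $35/24$ for $q=2$ \cite{Wu}, and the corresponding SLE exponent is $(12-\kappa)(4+\kappa)/(8\kappa)$ in general.

\begin{theorem}[{\bf Conformal covariance}]\label{t.cov}
Let $f:D\to D'$ be a conformal isomorphism between domains in which {\rm (C)} holds. For $D=D'=\C$ we allow any M\"obius map, working away from its pole. Then, almost surely,
\[
\mu^{f(\Gamma)}=f_*\bigl(|f'|^{2-\xi}\mu^\Gamma\bigr).
\]
If $(\Gamma_t)$ has compactly supported rates $v$, then $(f(\Gamma_t))$ is the limit process in $D'$ with rates $(v|f'|^{\xi-2})\circ f^{-1}$. For $D=\C$ and $v\equiv1$, the processes $(a\Gamma_t+b)_{t\geq 0}$ and $(\Gamma_{|a|^{\xi-2}t})_{t\geq 0}$ have the same law, for all $a\in\C\setminus\{0\}$ and $b\in\C$.
\end{theorem}

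For large $q$, the long-time behaviour differs from that of percolation.

\begin{theorem}[{\bf Failure of ergodicity}]\label{t.nonerg}
Let $2<q<4$, $D=\C$ and $v\equiv1$, and assume {\rm (C)}. Let $X$ be the indicator that there is an open circuit in $\{1\le|z|\le2\}$. Then
\[
\inf_{t\ge0}\Cov\bigl(X(\Gamma_0),X(\Gamma_t)\bigr)>0 .
\]
\end{theorem}

Let us describe the proofs. The pivotal measure is built by the plan of \cite{GPS2}, namely a {\bf coupling argument} followed by an {\bf $L^2$-approximation} by macroscopic quantities (Sections~\ref{s.coupling} and~\ref{s.measure}). To accommodate the dependence, we run the coupling outwards, as a killed Markov chain on link patterns. Separation of interfaces comes from a pigeonhole version of Kesten's argument \cite{K}.

The new step is in Section~\ref{s.stab}. Turn every edge that is updated before time $T$ into a four-valent vertex of the loop picture. A {\bf tangle} is a part of the resulting graph that is attached to the rest by at most two arcs. Whatever happens inside a tangle, it looks like a single arc from outside. Hence the updated edges that lie in no small tangle evolve autonomously, and they determine the large loops. A recursion modelled on \cite{DSV,GPS3} shows that these edges were already important at time $0$. This deals with obstacles 1) and 2). Obstacle 3) is handled in Subsection~\ref{ss.plane} by combining tangles with monotonicity.

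We do not treat $q=4$, or rates that stay positive up to the boundary of a domain. Nor do we decide whether the limit is ergodic for $1<q\le2$.

\section{Arms, tiles and loops}\label{s.back}

\subsection{Notation and basics}

We draw the model on its medial lattice, in lattice units, and write $N=1/\delta$. A {\bf tile} is a unit square centred at a point $x\in\Z^2$, and is identified with $x$. The corners of the tiles are alternately primal and dual, so that the primal diagonals are the edges of a square lattice. A tile is {\bf open}, $\omega(x)=1$, if it contains its primal diagonal, and {\bf closed} if it contains its dual diagonal. It carries two disjoint arcs that join the midpoints of its sides, called {\bf ports}, without crossing that diagonal. The arcs form loops, which we orient with the primal side on the left.

The critical FK measure gives weight $\sqrt q$ to each loop. Let $\phi$ be its infinite-volume version, under which all loops are finite. A quarter turn about a tile exchanges primal and dual and preserves the law of the unoriented loops. The heat-bath update of a tile is the update defined before Theorem~\ref{t.desc}, applied to its two arcs.

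Let $\Lambda_n(x)$ be the box of tiles at sup-distance at most $n$ from $x$, let $\Lambda_n=\Lambda_n(0)$, and let $B(x,R)$ be the Euclidean disk. A {\bf strand} of a box or a disk is an arc of a loop that has both ends on the boundary and otherwise lies in the interior. The {\bf link pattern} of a box is the pairing of its boundary ports by its strands. We will often use the following {\bf Markov property}: given the configuration in a box, the law of the outside depends only on the link pattern. Moreover, re-pairing the ends of two adjacent strands changes this law by a density between $1/q$ and $q$.

Let $A_4(x;r,R)$ be the event that at least two strands of $B(x,R)$ meet $\overline B(x,r)$. For $r=0$ we require that the two arcs of the tile $x$ lie on different strands. Define $A_6$ in the same way, with three strands. These are the usual alternating arm events, and we write $\pi_4(r,R)$ and $\pi_6(r,R)$ for their $\phi$-probabilities. Thus $x$ is $\eps$-important if $A_4(x;0,\eps N)$ holds, and $\alpha_\delta=\pi_4(0,N)$.

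Constants $c,C>0$ depend on $q$ and may change from line to line. Radii are rounded when needed. We use the following known facts. For (P1) and (P2), see \cite{DST} and \cite[Section 2]{DM}. For (P3)--(P5), which need $q<4$, see \cite[Section 6]{DMT}.

\begin{itemize}
\item[(P1)] {\bf Monotonicity and RSW.} The FKG inequality and the comparison between boundary conditions hold, also after conditioning on the states of any set of tiles. A rectangle of bounded aspect ratio has an open crossing, and likewise a dual crossing, with probability at least $c$. This is so whatever the states of the tiles at a distance comparable to its size.

\item[(P2)] {\bf Mixing.} If $A$ depends on $\Lambda_r$ and $B$ on the complement of $\Lambda_{2r}$, then $\phi[A\cap B]\asymp\phi[A]\phi[B]$. The ratio $2$ can be replaced by any ratio larger than $1$. In a domain containing $\Lambda_R$, the law on $\Lambda_r$, for $2r\leq R$, has a density with respect to $\phi$ that is bounded above and below. This density tends to $1$ as $R/r\to\infty$.

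\item[(P3)] {\bf Arm estimates.} We have $\pi_4(r,R)\asymp\pi_4(r,s)\pi_4(s,R)$ for $r\le s\le R$, and
\[
\pi_4(r,R)\ge c\,(r/R)^{2-c},\qquad \pi_6(r,R)\le C(r/R)^{2+c}\qquad(r\ge1).
\]
In particular, $\pi_4$ changes only by a bounded factor if the radii are multiplied by constants, if disks are replaced by boxes, or if $r=0$ is replaced by $r=1$.

\item[(P4)] {\bf Localization.} Let $T_1,\dots,T_4$ be the rectangles of width $s$ that cross $\Lambda_{16s}\setminus\Lambda_{8s}$ along the four half-axes. Let $F_R$ be the event that the inner end of each $T_i$ is joined to $\partial\Lambda_R$ within $T_i\cup(\Lambda_R\setminus\Lambda_{16s})$, by an open path for odd $i$ and by a dual path for even $i$. Then $\phi[F_R]\ge c\,\pi_4(s,R)$ for $R\ge32s$ and $s$ large.

\item[(P5)] {\bf Separation of ends.} Consider the ends on $\partial\Lambda_n$ of the arcs that cross $\Lambda_n\setminus\Lambda_{n/2}$. The probability that two of them are within distance $\eta n$ tends to $0$ with $\eta$, uniformly in $n\ge1/\eta$. This follows from the fact that the half-plane three-arm exponent is $2$.
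\end{itemize}

We record two consequences of (P3):
\begin{equation}\label{e.sum}
\sum_{|y|\le R}\pi_4(0,|y|)\le CR^2\pi_4(0,R),\qquad
\tau_\delta R^2\pi_4(0,R)\le C(R/N)^c\quad(1\leq R\le N).
\end{equation}

\subsection{The loop topology}

Loops are oriented closed curves in the Riemann sphere. The distance between two loops is the uniform spherical distance, minimized over orientation-preserving reparametrizations. A collection is a multiset of non-constant loops, only finitely many of which have diameter larger than any given positive number.

Let $\dd(\Gamma,\Gamma')$ be the infimum of those $\eta$ for which there is a partial bijection between $\Gamma$ and $\Gamma'$ such that matched loops are within distance $\eta$ and unmatched loops have diameter at most $2\eta$. This makes the space of collections complete and separable. The collection $\Gamma^\delta$ is that of $\omega$, scaled by $\delta$.

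The theorem of \cite{OAI} concerns unoriented loops in this topology, which suffices. Indeed, orientations alternate with nesting, so they are determined up to one global reversal. A shift by one tile performs that reversal, so in the limit it is decided by an independent fair coin.

\subsection{The limit of arm events}

The event $A_4(z;r,R)$, for $r>0$, makes sense for any collection. A {\bf visit} to a point is a loop together with a time at which it is at that point, in a parametrization that is not constant on any interval.

\begin{lemma}\label{l.cont}
If $\overline B(z,R)\subset D$, the indicator of $A_4(z;r,R)$ is almost surely continuous at $\Gamma$. Almost surely, no point of $D$ is visited three times by $\Gamma$.
\end{lemma}

\begin{proof}
The number of strands of $B(z,R)$ that meet $\overline B(z,r)$ is locally constant, unless $r$ or $R$ is a local extremal value of $|\gamma-z|$ for some loop $\gamma$. These values form a countable set. In the plane, scale invariance shows that a given radius belongs to this set with probability zero. The same holds in a domain, by (P2).

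Suppose that some point of a fixed compact set is visited three times. Then there is $R>0$ such that, for every small $r$ and all small $\delta$, the event $A_6(x;2rN,RN)$ holds at one of $O(r^{-2})$ grid points $x$. By (P3), for fixed $R$ this has probability $O(r^c)$.
\end{proof}

\section{Coupling argument}\label{s.coupling}

The strands of $\Lambda_s$ cut the box into faces. Each face is primal or dual, according to the side that the strands show to it. A {\bf marked pattern} at scale $s$ is a link pattern of $\Lambda_s$ together with two strands that border a common face. Its {\bf type} is the colour of that face.

The marked pair {\bf survives} to scale $R\ge s$ if its two strands are contained in two different strands of $\Lambda_R$. These then define a marked pattern at scale $R$, of the same type. By the Markov property, marked patterns form a killed Markov chain under $\phi$. If $\nu$ is a finite measure on marked patterns at scale $s$, we write $\nu^R$ for its evolution to scale $R$, and $|\nu|$ for its mass. By (P2),
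\begin{equation}\label{e.upper}
|\nu^R|\le C\pi_4(s,R)\,|\nu| .
\end{equation}

Let $E_0$ be the event that the two arcs of the tile $0$ lie on different strands of $\Lambda_R$. For $r\ge1$, let $E_r$ be the event that at least two strands of $\Lambda_R$ meet $\overline B(0,r)$. On $E_0$ the two strands define a marked pattern $\zeta_0$. On $E_r$, if there are exactly two, they define a marked pattern $\zeta_r$. (They border a common face, since a strand separating them would also meet the disk.)

\begin{proposition}[Coupling property]\label{p.coupling}
For every $\eta>0$, if $r\geq1$ and $R/r$ is large enough, then
\[
\bigl|\phi[\Psi(\zeta_0)\mid E_0]-\phi[\Psi(\zeta_r)\mid E_r]\bigr|\le\eta
\]
for every function $\Psi$ with $|\Psi|\le1$. Where $\zeta_r$ is not defined, $\Psi(\zeta_r)$ may be replaced by any random variable with values in $[-1,1]$.
\end{proposition}

In the next two lemmas all marked patterns have dual type. The other type is symmetric.

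\begin{lemma}\label{l.doeblin}
There are a constant $K\geq 32$ and, for large $s$, measures $\sigma_s$ at scale $Ks$, with the following properties.
\begin{itemize}
\item[(a)] For $R\ge Ks$ we have $|\sigma_s^R|\ge c\,\pi_4(s,R)$.
\item[(b)] For each $a>0$ there is $c(a)>0$ such that, for $s$ large enough, every $\nu$ at scale $s$ with $|\nu^{4s}|\ge a|\nu|$ satisfies $\nu^{Ks}\ge c(a)|\nu|\,\sigma_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A=\Lambda_{Ks}\setminus\Lambda_{16s}$, and let $W$ be the event that exactly four arcs cross $A$. On $W$, join the inner ends of these arcs in pairs, so that the face between the two resulting strands is dual, and mark these two strands. This gives a marked pattern $\zeta(\omega_A)$ at scale $Ks$ that depends only on the configuration $\omega_A$ in $A$. Define
\[
\sigma_s(\cdot)=\phi\bigl[W\cap F_{Ks}\cap\{\zeta(\omega_A)\in\cdot\,\}\bigr].
\]

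(a) We may assume that $R\ge4Ks$. On $W\cap F_R$ the marked pair of $\zeta(\omega_A)$ survives to scale $R$. On $W$, the true link pattern of $\Lambda_{Ks}$ differs from that of $\zeta(\omega_A)$ by at most one re-pairing. Hence, by (P2)--(P4),
\[
q\,|\sigma_s^R|\ge\phi[W\cap F_R]\ge c\,\pi_4(s,R)-C\pi_6(16s,Ks)\,\pi_4(2Ks,R)\ge(c-CK^{-c})\,\pi_4(s,R).
\]
The constants do not depend on $K$, and we now fix $K$ large.

(b) Start from a marked pattern and reveal the tiles along the continuations of its two strands, until they reach $\partial\Lambda_{4s}$ or the pair dies. By (P2) and (P5), there is $\eta=\eta(a)$ such that, with mass at least $a|\nu|/2$, the pair survives and its four ends are $\eta s$-separated. Condition on such an outcome.

The two strands divide the unrevealed part of $\Lambda_{4s}\setminus\Lambda_s$ that is accessible from $\partial\Lambda_{4s}$ into four sectors. Their revealed sides are alternately open and dual. Choose four corridors of width of order $\eta s$, at mutual distances of the same order, one for each sector. A corridor starts on the revealed side of its sector. It goes around the clockwise end of the sector at a distance of order $\eta s$, leaves $\Lambda_{4s}$, and finally crosses one of the rectangles $T_i$ transversally, inside $\Lambda_{12s}$. The open sectors are led to $T_1,T_3$ and the dual ones to $T_2,T_4$.

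Let $J$ be the event that the two open corridors are crossed lengthwise by open paths, and let $J^*$ be the dual event for the other two. Near an open corridor the only revealed boundary is wired. So by (P1), $J$ has probability at least $c(\eta)$, even given $\omega_A$ and the states in the dual corridors and in $T_2\cup T_4$. The symmetric statement holds for $J^*$.

Given $\omega_A$, the event $F_{Ks}$ is the intersection of an increasing event in $T_1\cup T_3$ and a decreasing event in $T_2\cup T_4$. Apply FKG twice, each time conditioning on the tiles assigned to the other colour, and then use (P2). For each configuration $u$ on $A$, we get
\begin{align*}
\phi[J\cap J^*\cap F_{Ks},\ \omega_A=u\mid\text{revealed}]
&\ge c(\eta)^2\,\phi[F_{Ks},\ \omega_A=u\mid\text{revealed}]\\
&\ge c\,c(\eta)^2\,\phi[F_{Ks},\ \omega_A=u].
\end{align*}

On $J\cap J^*\cap F_{Ks}$, both sides of each marked strand are connected to $\partial\Lambda_{Ks}$, so neither strand closes into a loop in $\Lambda_{Ks}$. A dual path through the common face separates their open sides, so they do not join each other. Thus the pair survives. If also $W$ holds, the marked pattern at scale $Ks$ must be $\zeta(\omega_A)$. This proves (b).
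\end{proof}

\begin{lemma}\label{l.scale}
For each $\eta>0$ there is an integer $n$ with the following property. Let $s$ be large, $s_k=K^ks$ and $R\ge s_{n+1}$. If $\nu$ at scale $s$ satisfies $|\nu^R|\ge\eta\,\pi_4(s,R)|\nu|$, then
\[
\nu^{s_{n+1}}\ge c\,\frac{|\nu^R|}{\pi_4(s_n,R)}\,\sigma_{s_n},
\]
where $c$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
Write $m(t)=|\nu^t|$. By \eqref{e.upper} and (P3),
\[
m(s_n)\ge c\,m(R)/\pi_4(s_n,R)\ge c\,\eta K^{-2n}m(s).
\]
Choose $n$ so that $c\eta K^{-2n}>K^{-3n}$. Then $m(s_{k+1})\ge K^{-3}m(s_k)$ for some $k<n$. Apply Lemma~\ref{l.doeblin} at scale $s_k$, with $a=K^{-3}$. Together with \eqref{e.upper}, it gives $m(t)\asymp m(s_k)\pi_4(s_k,t)$ for all $t\ge s_{k+1}$.

In particular $m(s_{n+1})\ge a_0\,m(s_n)$, with $a_0$ depending only on $q$. A second application of Lemma~\ref{l.doeblin}(b), at scale $s_n$, proves the claim.
\end{proof}

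\begin{proof}[Proof of Proposition~\ref{p.coupling}]
Choose an intermediate scale $s$, with $s/r$ and $R/s$ both large. Given $E_r$, the probability that three strands of $\Lambda_s$ meet $\overline B(0,r)$ is at most $C\pi_6(r,s)/\pi_4(r,s)\le C(r/s)^c$. We discard this event. The laws of $\zeta_0$ and $\zeta_r$ are then obtained by evolving two measures from scale $s$. By the quarter-turn symmetry, both laws give probability $1/2$ to each type.

It therefore suffices to compare two measures $\nu_1,\nu_2$ at scale $s$, of dual type, such that $|\nu_i^R|=1$ and $|\nu_i|\le C/\pi_4(s,R)$. The last bound follows from quasi-multiplicativity.

Take $n$ from Lemma~\ref{l.scale} and let $t_j=K^{(n+1)j}s$. Let $\lambda_j^+$ and $\lambda_j^-$ be the positive and negative parts of $\nu_1^{t_j}-\nu_2^{t_j}$. Their evolutions to scale $R$ have the same mass, say $w_j$. We have $w_{j+1}\le w_j\leq1$, and $|\lambda_j^\pm|\le C/\pi_4(t_j,R)$ by \eqref{e.upper}.

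If $w_j\ge C\eta$, then Lemma~\ref{l.scale} applies to both $\lambda_j^+$ and $\lambda_j^-$. Their evolutions to scale $t_{j+1}$ therefore have a common part, whose mass at scale $R$ is at least $cw_j$ by Lemma~\ref{l.doeblin}(a). This part cancels, so $w_{j+1}\le(1-c)w_j$. After a number of steps depending only on $\eta$, we have $w_j\le C\eta$. Finally, $\|\nu_1^R-\nu_2^R\|_{\rm TV}\le2w_j$.
\end{proof}

\section{The pivotal measure}\label{s.measure}

\subsection{General setup}

Fix $0<\eps\le1$ and a continuous function $g$ with compact support at distance more than $2\eps$ from $\partial D$. For $0<r<\eps$, put $\alpha_\delta(r)=\pi_4(rN,N)$. By Lemma~\ref{l.cont} and (P3), $\alpha_\delta(r)$ converges to some $\alpha(r)>0$ as $\delta\to0$. Let $Z_x$ and $Y_x$ be the indicators of $A_4(x;0,\eps N)$ and $A_4(x;rN,\eps N)$. We compare
\[
\mu_\eps^\delta(g)=\frac{\delta^2}{\alpha_\delta}\sum_xg(\delta x)Z_x
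\qquad\text{with}\qquad
\mu_\eps^{\delta,r}(g)=\frac{\delta^2}{\alpha_\delta(r)}\sum_xg(\delta x)Y_x .
\]

\begin{proposition}\label{p.L2}
We have $\displaystyle\lim_{r\to0}\limsup_{\delta\to0}\EE\bigl[(\mu_\eps^\delta(g)-\mu_\eps^{\delta,r}(g))^2\bigr]=0$.
\end{proposition}

\subsection{Proof of the $L^2$-approximation}

Let $H_x=Z_x/\alpha_\delta-Y_x/\alpha_\delta(r)$. The expectation in question is $\delta^4\sum_{x,y}g(\delta x)g(\delta y)\EE[H_xH_y]$.

Suppose first that $\ell=|x-y|\le\eps N/4$. If $Z_xZ_y=1$, there are four arms around $x$ and around $y$ up to distance $\ell/4$, and four arms from $B(x,2\ell)$ to distance $\eps N$. The other products are similar, and simpler when $\ell\le8rN$. So (P2) and (P3) give, for all $x,y$ in the sum,
\begin{equation}\label{e.twopoint}
\EE\Bigl[\Bigl(\frac{Z_x}{\alpha_\delta}+\frac{Y_x}{\alpha_\delta(r)}\Bigr)\Bigl(\frac{Z_y}{\alpha_\delta}+\frac{Y_y}{\alpha_\delta(r)}\Bigr)\Bigr]\le C_{\eps,g}\Bigl(\frac{N}{|x-y|+1}\Bigr)^{2-c}.
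\end{equation}
Fix a small $\rho\in(0,\eps)$. By \eqref{e.twopoint}, the pairs with $|x-y|\le\rho N$ or $\bigl||x-y|-\eps N\bigr|\le\rho N$ contribute $O(\rho^c)$. It remains to show that, for fixed $\rho$, the expectation $\EE[H_xH_y]$ tends to $0$ uniformly over the other pairs.

Let $R=\rho N/10$, and define $E_0$ and $E_{rN}$ in the box $\Lambda_R(x)$. First let $\Psi(\zeta)$ be the $\phi$-probability that the marked strands of $\zeta$ lie on different strands of $B(x,N)$. Proposition~\ref{p.coupling} gives
\begin{equation}\label{e.norm}
\frac{\alpha_\delta}{\phi[E_0]}-\frac{\alpha_\delta(r)}{\phi[E_{rN}]}\longrightarrow0
\end{equation}
as $\delta\to0$ and then $r\to0$. Both ratios lie in $[c_\rho,1]$.

Next, the box $\Lambda_R(x)$ avoids both $B(y,\rho N/4)$ and the circle $\partial B(y,\eps N)$. Hence $H_y$ depends on the tiles in this box only through the link pattern. By (P2), the conditional expectation of $|H_y|$ given these tiles is at most $C_\rho$.

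The law in $D$ of the configuration in the box has a bounded density $h$ with respect to $\phi$, and $h$ is a function of the link pattern. Now take
\[
\Psi(\zeta)=h(\zeta)\,\EE\bigl[H_y\,\mathbf 1\{\text{the marked strands lie on different strands of }B(x,\eps N)\}\bigm|\zeta\bigr].
\]
Then $|\Psi|\le C_\rho$, and
\[
\EE[H_xH_y]=\frac{\phi[E_0]}{\alpha_\delta}\,\phi[\Psi(\zeta_0)\mid E_0]-\frac{\phi[E_{rN}]}{\alpha_\delta(r)}\,\phi[\Psi(\zeta_{rN})\mid E_{rN}],
\]
where a variable bounded by $C_\rho$ takes the place of $\Psi(\zeta_{rN})$ if three strands meet the small disk. By Proposition~\ref{p.coupling} and \eqref{e.norm}, this tends to $0$. \qed

\subsection{The limit of the counting measures and a ratio limit theorem}

\begin{proof}[Proof of Theorem~\ref{t.desc}{\rm (i)}]
Couple the configurations so that $\Gamma^\delta\to\Gamma$ almost surely. By Lemma~\ref{l.cont} and bounded convergence, $\mu_\eps^{\delta,r}(g)$ converges in $L^2$ to
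\begin{equation}\label{e.mink}
\mu^r_\eps(g)=\frac1{\alpha(r)}\int g(z)\,\mathbf 1\{\Gamma\in A_4(z;r,\eps)\}\,dz .
\end{equation}
By Proposition~\ref{p.L2}, these variables are Cauchy in $L^2$ as $r\to0$. Their limit $\mu_\eps(g)$ is a function of $\Gamma$, and $\mu_\eps^\delta(g)\to\mu_\eps(g)$ in $L^2$. Using a countable dense family of test functions, we obtain a random measure $\mu_\eps$, and $\mu_\eps^\delta\to\mu_\eps$ vaguely in probability.

By \eqref{e.twopoint}, $\mu_\eps\otimes\mu_\eps$ does not charge the diagonal, so $\mu_\eps$ has no atoms. A point of its support is a limit of $\eps$-important tiles. The two visits to such a tile are separated by excursions to distance $\eps$, so they have distinct limits. With Lemma~\ref{l.cont}, the point is visited exactly twice.
\end{proof}

Note that $\mu_\eps$ increases as $\eps$ decreases, since this holds for $\mu_\eps^\delta$. Also $\EE\mu_\eps(g)\ge c_g\int g$ for $g\ge0$.

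\begin{proposition}\label{p.ratio}
There is $\xi<2$ such that, for every $b>0$,
\[
\lim_{N\to\infty}\frac{\pi_4(0,N/b)}{\pi_4(0,N)}=\lim_{r\to0}\frac{\alpha(br)}{\alpha(r)}=b^{\xi}.
\]
\end{proposition}

\begin{proof}
Apply \eqref{e.norm} twice, with outer radii $N$ and $N/b$. This shows that $\pi_4(0,N/b)/\pi_4(0,N)$ differs from $\pi_4(rN,N/b)/\pi_4(rN,N)$ by an error that vanishes as $N\to\infty$ and then $r\to0$. For fixed $r$, the second ratio converges to $\alpha(br)/\alpha(r)$. So both limits exist and are equal. The limit is positive, monotone and multiplicative in $b$, hence a power of $b$. The bound $\xi<2$ comes from (P3).
\end{proof}

\section{Stability}\label{s.stab}

\subsection{Tangles}

Fix a configuration $\omega$ and a finite set $S$ of tiles. A {\bf modification} is a configuration that agrees with $\omega$ outside $S$.

Consider the graph whose vertices are the ports and the midpoints of the arcs, and whose edges are the half-arcs. For each tile of $S$, identify the midpoints of its two arcs. Call the resulting graph $\cG(\omega,S)$. Each tile of $S$ becomes a vertex of degree $4$, and all other vertices have degree $2$. The graph is the same for all modifications, and the loops of any modification are edge-disjoint closed trails in it.

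A {\bf tangle} is a finite set of vertices with at most two boundary edges. All degrees are even, so every finite set has an even number of boundary edges. A tile of $S$ is {\bf $\rho$-essential} if it belongs to no tangle of diameter at most $\rho N$. Let $S^*_\rho$ be the set of $\rho$-essential tiles.

\begin{lemma}\label{l.tangle}
Suppose that $\rho N\ge10$, and let two modifications agree on $S^*_\rho$.
\begin{itemize}
\item[(a)] For each $x\in S^*_\rho$, the four ports of $x$ are paired by the rest of the configuration in the same way in both.
\item[(b)] Their loop collections, scaled by $\delta$, are within $\dd$-distance $C_*\rho$, where $C_*$ is an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y\in S\setminus S^*_\rho$, and let $V\ni y$ be a tangle of diameter at most $\rho N$. In every modification, a loop that enters $V$ by one boundary edge must leave it by the other. So the order in which the loops traverse the edges outside $V$ does not depend on the state of $y$. By definition $V$ contains no essential tile. Changing the non-essential tiles one at a time proves (a).

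For the same reason, changing $y$ does not affect the link pattern of any box that contains $V$ in its interior. Partition the lattice into squares of side $\rho N$, and colour them periodically with $36$ colours, so that the concentric squares of side $5\rho N$ of any one colour are disjoint.

Make all the required changes in the squares of one colour. This preserves the link pattern of each enlarged square of that colour. Hence the loops that are not contained in one such square correspond bijectively before and after the change, and corresponding loops differ only inside these squares. The collection thus moves by $O(\rho)$. Repeating this for the $36$ colours proves (b).
\end{proof}

\subsection{Four arms in the presence of updates}

Let $\tilde A(x;r,R)$ be the event that $\cG(\omega,S)$ contains four edge-disjoint paths from $\overline B(x,r)$ to the complement of $B(x,R)$. For $r=0$, we add $x$ to $S$ and ask for four such paths from the vertex $x$. This event is increasing in $S$, and it depends only on the tiles that meet the annulus. If none of these tiles (other than the centre) is in $S$, it is the ordinary four-arm event, up to a bounded change of the radii.

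By Menger's theorem and parity, if $\tilde A(x;0,R)$ fails, then $x$ lies in a tangle contained in $B(x,R)$. In particular,
\begin{equation}\label{e.menger}
x\in S^*_\rho\quad\Longrightarrow\quad\tilde A(x;0,\rho N/2).
\end{equation}

\begin{lemma}\label{l.arms}
Let $\omega$ have law $\phi$. Let $S$ be an independent random subset of a finite set of tiles, containing each tile independently with probability at most $\theta=T\tau_\delta$. Then, for $0\le r<R\le N$, and for $10\delta\le\eps\le\rho/8\le1/8$,
\begin{align}
\PP[\tilde A(x;r,R)]&\le C_T\,\pi_4(r,R),\label{e.st1}\\
\PP[\tilde A(x;0,\rho N)\setminus A_4(x;0,\eps N)]&\le C_T\,T\,\eps^c\,\pi_4(0,\rho N).\label{e.st2}
\end{align}
The constant $C_T$ is bounded for bounded $T$.
\end{lemma}

\begin{proof}
Let $\tilde\pi(r,R)$ be the supremum of the probability in \eqref{e.st1} over $x$ and over the allowed laws of $S$. Set it equal to $1$ when $R\le r+10$.

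Let $y$ be at distance $\ell\in[4r,R/4]$ from $x$, with $\ell>0$. Suppose that $\tilde A(x;r,R)$ holds for some set $S'\cup\{y\}$, where $S'\subset S$, but not for $S'$. We claim that $\tilde A(y;0,\ell/4)$ holds. Otherwise, $y$ lies in a tangle of $\cG(\omega,S'\cup\{y\})$ inside $B(y,\ell/4)$. At most one of the four paths passes through this tangle. That path can be rerouted through it along a loop of $\omega$, which does not need the identification at $y$. This is a contradiction.

The events $\tilde A(x;r,\ell/2)$ and $\tilde A(x;2\ell,R/2)$ hold as well. By monotonicity, all three events hold for $S$. They do not depend on whether $y\in S$, and they concern well-separated regions. (If $\ell$ is bounded, we keep only the last event.) Now remove from $S$, one at a time, the tiles of a set $I$ of such points $y$. By (P2), this lowers the probability of $\tilde A(x;r,R)$ by at most
\begin{equation}\label{e.russo}
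C\theta\sum_{y\in I}\tilde\pi(r,\ell/2)\,\tilde\pi(0,\ell/4)\,\tilde\pi(2\ell,R/2),\qquad \ell=|y-x| .
\end{equation}

Take $I=\{y\ne x:4r\le|y-x|\le R/4\}$. After the removal, $\tilde A(x;r,R)$ implies $A_4(x;5r+5,R/5)$, which has probability at most $C_1\pi_4(r,R)$. We take $C_1$ large enough that this bound also covers, trivially, the cases in which $R/(r+1)$ is bounded.

Assume inductively that $\tilde\pi\le2C_1\pi_4$ for all outer radii up to $R/2$. Then (P3), \eqref{e.sum} and \eqref{e.russo} give
\[
\tilde\pi(r,R)\le\bigl(C_1+CC_1^3\,\theta R^2\pi_4(0,R)\bigr)\pi_4(r,R)\le\bigl(C_1+CC_1^3\,T(R/N)^c\bigr)\pi_4(r,R).
\]
So the induction continues up to $R=c_TN$, for some $c_T>0$. For $c_TN\le R\le N$, use $\tilde\pi(r,R)\le\tilde\pi(r,c_TN)$ and (P3). This proves \eqref{e.st1}.

For \eqref{e.st2}, take $r=0$, $R=\rho N$ and $I=\{y:0<|y-x|\le2\eps N\}$. After the removal, $\tilde A(x;0,\rho N)$ implies $A_4(x;0,\eps N)$. So the probability in \eqref{e.st2} is at most \eqref{e.russo}, which is bounded using \eqref{e.st1} and \eqref{e.sum}.
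\end{proof}

\subsection{Stability of the dynamics}

Let $v$ have compact support in $D$. We realize the dynamics by a Poisson process $\cP^\delta$ of {\bf rings} $(x,t,U)$, with $t\le T$, independent of the initial configuration $\omega_0$. Let $\cP_\eps^\delta$ consist of the rings at tiles that are $\eps$-important in $\omega_0$. For $\cQ\subset\cP^\delta$, let $\Gamma^{\delta,\cQ}$ be the evolution in which only the rings of $\cQ$ are used.

\begin{proposition}\label{p.stab}
Let $\rho$ be small, $\eps\le\rho/16$, and $\delta\le\eps/10$. With probability at least $1-C_{T,\rho,v}\,T^2\eps^c$,
\[
\sup_{t\le T}\dd\bigl(\Gamma^{\delta,\cQ}_t,\Gamma_t^\delta\bigr)\le C_*\rho
\qquad\text{for all }\cQ\text{ with }\cP_\eps^\delta\subset\cQ\subset\cP^\delta .
\]
The constant $C_{T,\rho,v}$ is bounded for bounded $T$.
\end{proposition}

\begin{proof}
Let $S$ be the set of tiles that ring. There are $O(N^2)$ possible tiles, each of which rings with probability $O(T\tau_\delta)$. Use \eqref{e.menger} and \eqref{e.st2}, together with (P2) if $D\neq\C$. Since $N^2\tau_\delta\alpha_\delta=1$, we get
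\begin{equation}\label{e.ess}
\PP[\text{some tile of }S^*_\rho\text{ is not }\eps\text{-important in }\omega_0]\le C_{T,\rho,v}\,T^2\eps^c .
\end{equation}

Outside this event, $\cQ$ contains every ring at an essential tile. At all times, both evolutions are modifications of $\omega_0$. The result of an update depends only on its mark and on the pairing of the ports by the rest of the configuration. By Lemma~\ref{l.tangle}(a) and induction over the rings, the two evolutions agree on $S^*_\rho$ at all times. Now apply Lemma~\ref{l.tangle}(b).
\end{proof}

\section{The limit of the dynamics}

\subsection{Convergence for compactly supported rates}

Fix $T$, a sequence $\delta\to0$, and a sequence $\eps_k\downarrow0$ with $\eps_1$ small. By Theorem~\ref{t.desc}(i), we can couple the initial configurations so that, almost surely, $\Gamma^\delta\to\Gamma$ and $v\mu_{\eps_k}^\delta\to v\mu_{\eps_k}$ for every $k$.

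Given $\omega_0$, the processes $\cP^\delta_{\eps_1}$ and $\cP^\delta_{\eps_{k+1}}\setminus\cP^\delta_{\eps_k}$ are independent and Poisson, and their intensities converge. So we can also couple them with finite Poisson processes $\cP_{\eps_1}\subset\cP_{\eps_2}\subset\cdots$, where $\cP_{\eps_k}$ has intensity $v\mu_{\eps_k}\otimes dt\otimes dU$. We do this so that, for each $k$, the numbers of points, their times and their marks eventually agree, and the positions converge. The union $\cP$ of these processes has intensity $v\mu\otimes dt\otimes dU$. Its points are located at distinct double points of $\Gamma$.

Fix $k$ and $\cQ\subset\cP_{\eps_k}$, and let $\cQ^\delta$ be the corresponding set of rings. The two visits to each tile of $\cQ^\delta$ converge to the two visits to the limit point. Indeed, they have distinct limits along any subsequence, and by Lemma~\ref{l.cont} there is no third visit.

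Cut the loops at these visits. The finitely many resulting pieces converge as curves, and their cyclic order along the loops is eventually the same as in the limit. The outcome of each update depends only on this order, the marks and the order of the times. Therefore
\begin{equation}\label{e.finite}
\sup_{t\le T}\dd\bigl(\Gamma_t^{\delta,\cQ^\delta},\Gamma_t^\cQ\bigr)\longrightarrow0\qquad\text{almost surely.}
\end{equation}

Now pass to the limit in Proposition~\ref{p.stab}, for the finitely many sets $\cQ$ between $\cP_{\eps_k}$ and $\cP_{\eps_l}$, and let $l\to\infty$. We find that, if $\eps_k\le\rho/16$, then with probability at least $1-C_{T,\rho,v}T^2\eps_k^c$,
\begin{equation}\label{e.net}
\sup_{t\le T}\dd\bigl(\Gamma^\cQ_t,\Gamma_t^{\cP_{\eps_k}}\bigr)\le2C_*\rho
\qquad\text{for all finite }\cQ\text{ with }\cP_{\eps_k}\subset\cQ\subset\cP .
\end{equation}
Since $\rho$ and $k$ are arbitrary, the paths $\Gamma^\cQ$ almost surely form a Cauchy net for the uniform distance. Let $(\Gamma_t)$ be the limit, which is a c\`adl\`ag path. By Proposition~\ref{p.stab}, \eqref{e.finite} and \eqref{e.net},
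\begin{equation}\label{e.conv}
\sup_{t\le T}\dd(\Gamma_t^\delta,\Gamma_t)\longrightarrow0\qquad\text{in probability.}
\end{equation}
This proves the convergence in Theorem~\ref{t.main}(i), and Theorem~\ref{t.desc}(ii). Stationarity and reversibility pass to the limit.

\subsection{The Markov property and non-triviality}\label{ss.markov}

Let $G$ be bounded and Lipschitz. Put $P_t^\delta G=\EE[G(\Gamma_t^\delta)\mid\omega_0]$ and $P_tG=\EE[G(\Gamma_t)\mid\Gamma_0]$. In the above coupling, given all the initial configurations, each process is driven by Poisson points with its own prescribed intensity. So \eqref{e.conv} implies $P_t^\delta G\to P_tG$ in $L^1$. Consequently, for every bounded continuous $\psi$,
\begin{equation}\label{e.strong}
\EE\bigl|P^\delta_tG-\psi(\Gamma_0^\delta)\bigr|\longrightarrow\EE\bigl|P_tG-\psi(\Gamma_0)\bigr| .
\end{equation}

Choose $\psi$ so that the right side is at most $\eta$. Let $F$ be a continuous function of the collections at finitely many times up to $s$, with $|F|\le1$. By the discrete Markov property, stationarity and \eqref{e.strong},
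\[
\limsup_{\delta\to0}\bigl|\EE[F\,G(\Gamma^\delta_{s+t})]-\EE[F\,\psi(\Gamma_s^\delta)]\bigr|\le\eta .
\]
Both expectations converge. Letting $\eta\to0$ gives $\EE[F\,G(\Gamma_{s+t})]=\EE[F\,(P_tG)(\Gamma_s)]$, which is the Markov property.

Let $\Gamma^z$ be $\Gamma$ switched at $z$. It always differs from $\Gamma$, and $\EE\mu_{\eps_1}(v)>0$. So for small $\rho$, the set $\{z:\dd(\Gamma,\Gamma^z)>3C_*\rho\}$ has positive expected $v\mu_{\eps_1}$-measure. Fix such a $\rho$, and fix $\eps_k\le\rho/16$. For small $T$, with probability at least $cT$, the process $\cP_{\eps_k}$ consists of a single update, which is located in this set and performs a switch. The bound \eqref{e.net} fails with probability $O(T^2)$. Hence $\Gamma_T\ne\Gamma_0$ with positive probability. This completes the proof of Theorem~\ref{t.main}(i).

\subsection{Homogeneous rates in the plane}\label{ss.plane}

Here we use the monotone form of the update: a tile becomes open if and only if $U$ is at most its conditional probability of being open. This does not change the law of the dynamics.

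Call $v$ an {\bf $M$-cutoff} if it is continuous, has compact support, takes values in $[0,1]$, and equals $1$ on $[-M,M]^2$. Run the dynamics for all cutoffs from the same $\omega_0$, using thinnings of the same rings.

Let $\omega^-_t$ and $\omega^+_t$ be the stationary dynamics in $\Lambda_{MN}$ with free and wired boundary conditions, driven by these rings. Couple their initial states so that $\omega_0^-\le\omega_0\le\omega_0^+$. By (P1), this can be done so that, for fixed $L$, the three agree on $\Lambda_{2LN}$ with probability tending to $1$ as $M\to\infty$, uniformly in $\delta$. The evolution for any $M$-cutoff lies between $\omega_t^-$ and $\omega_t^+$ at all times.

For fixed $\delta$, it follows from (P2) that the cutoff dynamics converge locally in probability as $M\to\infty$. Their limit is, by definition, the dynamics with $v\equiv1$. We need the following uniform version.

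\begin{proposition}\label{p.cutoff}
For every $t$ and $\eta>0$ there is $M$ such that the following holds for all small $\delta$. The loop collections at time $t$ for any two $M$-cutoffs are within distance $\eta$, with probability at least $1-\eta$.
\end{proposition}

\begin{proof}
Let $\omega$ and $\omega'$ be the two configurations at time $t$. Both have law $\phi$. We choose parameters $L,\rho,\eps,\eta',M$, in this order. Each exceptional event below can be given an arbitrarily small probability.

Fix a large $L_0$. By (P1), we can choose $L$ so that, with high probability, every loop of $\omega'$ that meets $\Lambda_{L_0N}$ is contained in $\Lambda_{LN}$. Let $\rho$ be small. Let $S$ be the set of tiles of $\Lambda_{2LN}$ that ring by time $t$. With high probability, $\omega$, $\omega'$ and $\omega_t^\pm$ all agree on $\Lambda_{2LN}\setminus S$.

Each update preserves the stationary measure, so $\omega_t^-$ is independent of $S$. On $\Lambda_{3LN}$, its law is close to $\phi$. Hence the estimate \eqref{e.ess} applies with $\omega_t^-$ in place of $\omega_0$. For small $\eps$, with high probability, every $\rho$-essential tile of $S$ in $\Lambda_{LN}$ is $\eps$-important in $\omega_t^-$.

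We claim that, with high probability, no $\eps$-important tile of $\omega^-_t$ in $\Lambda_{LN}$ is closed in $\omega_t^-$ and open in $\omega_t^+$. Take a finite family of boxes of radius $n=\eps N/10$, whose concentric boxes of radius $n/4$ cover $\Lambda_{LN}$. By (P5), for small $\eta'$, with high probability the ends of the crossing arcs of $\omega_t^-$ are $\eta'n$-separated in each of these boxes. On the boundary of each box, take a bounded number of intervals of length $\eta'n/2$ whose middle halves cover the boundary.

The event that two given intervals are joined by an open path in their box is increasing. By (P2), its probabilities under the two laws differ by $o(1)$ as $M\to\infty$. There are boundedly many such events. Since $\omega_t^-\le\omega_t^+$, with high probability they all have the same outcome in the two configurations.

Now let $x$ be $\eps$-important and closed in $\omega_t^-$, and consider a box that has $x$ in its central part. The four arcs from $x$ to the boundary divide the box into four sectors, and no open path of $\omega_t^-$ passes from one sector to another. Take two intervals around two opposite ends of these arcs. They meet disjoint pairs of sectors, so they are not joined in $\omega_t^-$. Opening $x$ joins them, along the open sides of the two strands. Hence $x$ is closed in $\omega_t^+$ too, and the claim follows.

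So, with high probability, $\omega$ and $\omega'$ agree at all essential tiles in $\Lambda_{LN}$. Let $\omega''$ equal $\omega'$ in $\Lambda_{LN}$ and $\omega$ elsewhere. By Lemma~\ref{l.tangle}(b), the loops of $\omega''$ are within $C_*\rho$ of those of $\omega$. On the other hand, $\omega''$ and $\omega'$ have the same loops meeting $\Lambda_{L_0N}$. All their other loops have spherical diameter $O(1/L_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}{\rm (ii)}]
By Proposition~\ref{p.cutoff} and part (i), the finite-dimensional distributions for $v\equiv1$ converge. Their limit is also the limit, as $M\to\infty$, of the continuum processes for any choice of $M$-cutoffs.

The coupling keeps the initial configuration fixed. So $P_t^\delta G$ is approximated in $L^1$ by its cutoff versions, uniformly in small $\delta$. Hence \eqref{e.strong} remains true, and the Markov property follows as before.

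Finally, the discrete Dirichlet form is increasing in $v$. By the variational formula for the resolvent, the quantity $\int_0^\infty e^{-t}\EE[G(\Gamma_0^\delta)G(\Gamma^\delta_t)]\,dt$ is decreasing in $v$, and this passes to the limit. If the homogeneous limit were constant in time, the cutoff limits would be constant too, contrary to part (i).
\end{proof}

\section{Conformal covariance}

\begin{proof}[Proof of Theorem~\ref{t.cov}]
The collection $f(\Gamma)$ is a $\CLE_\kappa$ in $D'$, so $\mu^{f(\Gamma)}$ is defined. Fix $\eta>0$. Consider a small disk on a neighbourhood of which $a/(1+\eta)\le|f'|\le a(1+\eta)$, for some $a>0$. Let $g\ge0$ be continuous and supported in this disk, and put $b=a(1+\eta)$.

For each small $\eps$ there is $\eps'>0$ such that, for all small $r$ and all $z$ in the disk,
\[
f(\overline B(z,r))\subset\overline B(f(z),br),\qquad B(f(z),\eps')\subset f(B(z,\eps)).
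\]
So $\Gamma\in A_4(z;r,\eps)$ implies $f(\Gamma)\in A_4(f(z);br,\eps')$. Change variables in \eqref{e.mink}, let $r\to0$, and use Proposition~\ref{p.ratio}. This gives, almost surely,
\[
\mu_\eps^\Gamma(g)\le b^{\xi}\,\frac{(1+\eta)^2}{a^2}\,\mu_{\eps'}^{f(\Gamma)}(g\circ f^{-1}).
\]
This is an inequality between measures. Letting $\eps\to0$, we get
\[
f_*\bigl(|f'|^{2-\xi}\mu^\Gamma\bigr)\le(1+O(\eta))\,\mu^{f(\Gamma)}
\]
on the image of the disk. Cover the domain by countably many such disks and let $\eta\to0$. The same argument for $f^{-1}$ gives the reverse inequality.

It follows that $f$ maps the Poisson process of Theorem~\ref{t.desc}(ii) to the one for $f(\Gamma)$, with the stated rates. Switching commutes with $f$. The limit in Theorem~\ref{t.desc}(ii) is taken along all finite subsets, so it involves no Euclidean cutoff and also commutes with $f$. This proves the covariance of the process.

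The last assertion follows by applying this to $M$-cutoffs and letting $M\to\infty$, since the limit does not depend on the choice of cutoffs.
\end{proof}

\section{Failure of ergodicity for $q>2$}

The reason for Theorem~\ref{t.nonerg} is that the energy fluctuations are macroscopic for $q>2$, but move too slowly to be seen on our time scale. The argument is in the spirit of the bound of Li and Sokal \cite{LS}.

Let $\Delta(n)$ be the difference between the probabilities that the central tile of $\Lambda_n$ is open under wired and under free boundary conditions. By \cite[Theorem 1.6 and Section 5]{DM}, $\Delta$ is quasi-multiplicative and
\[
\Cov(\omega(x),\omega(y))\le C\Delta(|x-y|+1)^2 .
\]
Under (C), $\Delta$ has exponent $3\kappa/8-1$, uniformly in the inner scale \cite{LWZ,Pei}. For $2<q<4$ this exponent is less than $1$. Hence
\begin{equation}\label{e.iota}
\Delta(n)\le C(N/n)^{1-c}\Delta(N)\qquad(1\le n\le N).
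\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.nonerg}]
First note that $X$ can be read from the loops. It equals $1$ exactly when two conditions hold:
\begin{itemize}
\item no loop meets both boundary circles;
\item some loop in the annulus surrounds the origin, or the innermost loop surrounding the inner disk is counterclockwise.
\end{itemize}
As in Lemma~\ref{l.cont}, this is an almost surely continuous function of $\Gamma$. Here we also use that distinct $\CLE_\kappa$ loops surrounding the origin are at distinct distances from it.

Let $\cE=\sum_{x\in\Lambda_{N/2}}\omega(x)$. By \eqref{e.iota},
\[
\Var(\cE)\le CN^2\sum_{n\le 2N}n\Delta(n)^2\le CN^4\Delta(N)^2,\qquad\text{and}\qquad N\Delta(N)\to\infty .
\]
Given $X=1$, the configuration inside the outermost open circuit dominates the wired measure on a box of radius $4N$ around any $x\in\Lambda_{N/2}$. By (P1) and self-duality, $\Cov(X,\omega(x))\ge c\Delta(N)$. Thus $\Cov(X,\cE)\ge cN^2\Delta(N)$.

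Consider the semigroup $P_t^\delta$ for any cutoff. It is self-adjoint, and the Dirichlet form of $\cE$ is at most $C\tau_\delta N^2\le CN^2$. By the spectral theorem and the inequality $(1-e^{-u})^2\le u$,
\[
\|P_t^\delta\cE-\cE\|_2\le C\sqrt t\,N=o\bigl(N^2\Delta(N)\bigr).
\]
By the Cauchy--Schwarz inequality, for fixed $t$ and small $\delta$,
\[
\Cov\bigl(X(\Gamma_0^\delta),X(\Gamma^\delta_{2t})\bigr)=\Var(P_t^\delta X)\ge\frac{\Cov(X,P_t^\delta\cE)^2}{\Var(\cE)}\ge c .
\]
The constant $c$ depends neither on $t$ nor on the cutoff. Remove the cutoff and let $\delta\to0$.
\end{proof}

\end{document}
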